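\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Sph}{\mathbf S}
\newcommand{\TT}{\mathbf T}
\newcommand{\Paths}{\mathbf P}
\newcommand{\PP}{\mathbb P}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathsf E}
\newcommand{\m}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\Av}{Av}

\title[Return times for spherical averages]{Return times for spherical averages\\ in actions of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
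We prove a multiple term return times theorem for averages over spheres in a non-elementary hyperbolic group with an arbitrary finite symmetric generating set. The averages of $f_1(gx_1)\cdots f_k(gx_k)$ converge almost surely along residue classes of radii, and the exceptional set for each point does not depend on the actions chosen after it. The functions may be taken in the closed H\"older range, with $L\log L$ in place of $L^1$. The case $k=1$ extends the theorem of Bufetov, Klimenko and Series on Fuchsian groups. For groups with property~(T) we obtain all exponents greater than one.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Formulation of the main result}
Fix a group $G$ and a finite symmetric generating set $G_0$. Write $|g|$ for the word length and $S(n)=\{g:|g|=n\}$. Given $k$ measure-preserving actions of $G$ on probability spaces $(X_i,\mu_i)$, and real functions $f_i$ on $X_i$, we study the averages
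\begin{equation}\label{eq:avg}
\Sph_n(f_1\otimes\dots\otimes f_k)(x_1,\dots,x_k)=\frac1{\#S(n)}\sum_{g\in S(n)}f_1(gx_1)\cdots f_k(gx_k).
\end{equation}

Bufetov, Klimenko and Series \cite{BKS} treated the case $k=1$, for a non-elementary Fuchsian group generated by the side pairings of a fundamental domain with even corners (some triangles and quadrilaterals are excluded, see \cite[Assumption~1.1]{BKS}). They showed that $\Sph_{2n}f$ converges almost surely and in $L^1$ for $f\in L\log L$.

We show that convergence persists when the sphere is weighted by the values of other functions along typical orbits, and that the same weights serve for all actions at once. We also drop every assumption on the generators and allow any non-elementary hyperbolic group. This includes all finitely generated non-elementary Fuchsian groups.

The order of quantifiers is that of Rudolph \cite{Rud98}, and the terminology is from \cite{ZK1}. A statement holds for \emph{universally almost every} $(x_1,\dots,x_k)$ if
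\begin{itemize}
\item for every choice of the first action and of $f_1$ there is a set $X_1'\subset X_1$ of full measure such that,
\item for every $x_1\in X_1'$ and every choice of the second action and of $f_2$, there is a set $X_2'\subset X_2$ of full measure such that, and so on,
\end{itemize}
the statement being true for every $x_k\in X_k'$ at the last step. Thus each action may be chosen with knowledge of all the preceding points.

\begin{introthm}\label{thm:main}
Let $G$ be a non-elementary hyperbolic group with a finite symmetric generating set $G_0$. There is an integer $d=d(G,G_0)\ge1$ with the following property. Let $k\ge1$ and let $p_1,\dots,p_k\in[1,\infty]$ satisfy
\begin{equation}\label{eq:holder}
1/p_1+\dots+1/p_k\le1.
\end{equation}
Take $f_i\in L^{p_i}(X_i,\mu_i)$, where $L^1$ is to be replaced by $L\log L$. Then the limits
\[
\lim_{n\to\infty}\Sph_{dn+r}(f_1\otimes\dots\otimes f_k)(x_1,\dots,x_k),\qquad r=0,\dots,d-1,
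\]
exist for universally almost every $(x_1,\dots,x_k)$. In the last variable the convergence also holds in $L^1(\mu_k)$.

For the groups and generators of \cite{BKS}, the same is true along the whole sequence of even radii.
\end{introthm}

For $k\ge2$ this does not follow from the case $k=1$ and Fubini's theorem, which would give an exceptional set of $x_1$ depending on $X_2,\dots,X_k$. The limits are described in Remark~\ref{rem:limit}.

The space $L\log L$ cannot be replaced by $L^1$, by Tao's example for the free group \cite{Tao}. Even radii do not suffice for general generators. Indeed, let $\ZZ/2*\ZZ/3=\langle a\rangle*\langle b\rangle$, with $G_0=\{a,b,b^{-1}\}$, act on two points so that $a$ swaps them and $b$ fixes them. Then $\Sph_{2n}f=(-1)^nf$ whenever $f$ has mean zero.

One would like to have all exponents $p_i>1$, without condition \eqref{eq:holder}. We prove this for Kazhdan groups.

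\begin{introthm}\label{thm:T}
If in addition $G$ has property \textup{(T)}, then the limits in Theorem~\ref{thm:main} exist universally almost everywhere for arbitrary $p_1,\dots,p_k>1$, and the convergence is exponentially fast.
\end{introthm}

For other hyperbolic groups, and in particular for Fuchsian groups, we have not been able to remove \eqref{eq:holder}. For $\ZZ$ and $k=2$ it is known not to be necessary \cite{DLTT}.

The proof of Theorem~\ref{thm:main} does not need a reversible coding. We show that in Cannon's coding every group element is, up to bounded factors, the quotient of two paths that end at the same vertex. Spherical averages are therefore dominated by the integral of a reverse martingale. Together with a mean ergodic theorem, this gives convergence at each \emph{individual} point which is generic, in the sense of the martingale, for an ergodic measure.

It remains to produce such points. We call a point \emph{regular} if it is generic in this sense, and stays so whenever we repeatedly adjoin to the current tuple a random point drawn from its own limit measure. The central result, Theorem~\ref{thm:regular}, says that a regular point paired with almost any point of any action is again regular. It can be applied any number of times, and its proof uses no structure theory.

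\subsection{Organization of the paper}
Section~\ref{sec:notation} fixes notation. In Section~\ref{sec:coding} we cover spheres by quotients of paths. Section~\ref{sec:markov} contains the mean ergodic theorem, the martingale, and the passage from generic points to spheres. In Section~\ref{sec:main} we state Theorem~\ref{thm:regular} and deduce Theorems~\ref{thm:main} and~\ref{thm:T}. Theorem~\ref{thm:regular} is proved in Section~\ref{sec:regular}.

\subsection{Historical remarks}
For free groups, pointwise convergence of spherical averages is due to Nevo and Stein \cite{NS} in $L^p$, $p>1$, and to Bufetov \cite{Buf} in $L\log L$. The latter proof, like that of \cite{BKS}, rests on Rota's martingale theorem \cite{Rota}. For hyperbolic groups, Fujiwara and Nevo \cite{FN} obtained convergence results under a mixing assumption, and Ces\`aro convergence was proved in \cite{BKK,PS}. Bowen and Nevo \cite{BN} proved the $L^p$ and $L\log L$ maximal inequalities for balls, and, under a hypothesis on the boundary, a pointwise theorem for certain measures on shells. The idea of averaging along an amenable equivalence relation over the boundary is theirs. Related mean convergence and finite index phenomena appear in \cite{BBR,Bow}. Lemma~\ref{lem:ext} and Step~1 of Lemma~\ref{lem:cover} are variants of results of Arzhantseva and Lysenok \cite{AL}. Step~2 adapts the magic word argument of symbolic dynamics.

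For $\ZZ$, the return times theorem is due to Bourgain, with a proof by an orthogonality criterion given by Bourgain, Furstenberg, Katznelson and Ornstein \cite{BFKO}. Rudolph found a proof by joinings \cite{Rud94} and then proved the multiple term theorem \cite{Rud98}. Zorin-Kranich \cite{ZK1} reproved the latter using the cubes and nilfactors of Host and Kra \cite{HK}. The two term theorem was extended to amenable groups in \cite{OW,ZK2}. Our Lemma~\ref{lem:orth} is a relative form of the criterion of \cite{BFKO}. Self-joinings and an induction that preserves a strong form of genericity come from Rudolph's work, and the idea of carrying all cubes through the induction comes from \cite{ZK1}. We know of no earlier return times theorem for spherical averages, even on free groups.

\section{Definitions and notation}\label{sec:notation}

Throughout, $G$ is non-elementary hyperbolic and $G_0$ is fixed. The letters $C,c$ denote positive constants that may change from line to line. For a function $\Phi$ on a $G$-set we write $\Sph_n\Phi=\Av_{g\in S(n)}\Phi\circ g$, where $\Av$ is the uniform average. Products carry the diagonal action.

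\subsection{Geometry}
The Gromov product $(g|h)=\frac12(|g|+|h|-|g^{-1}h|)$ satisfies $(g|h)\ge\min\{(g|z),(z|h)\}-\delta$ for some $\delta\ge0$.

\begin{lemma}\label{lem:ext}
There is an integer $K$ such that for any $g_1,g_2,z\in G$ one can find $a\in G$ with $|a|\le K$ and $|g_iaz|\ge|g_i|+|z|$ for $i=1,2$.
\end{lemma}

\begin{proof}
Take four loxodromic elements with disjoint pairs of fixed points. For some $K_0$, sufficiently high powers $a_1,\dots,a_4$ of them satisfy $(a_i|a_j),(a_i^{-1}|a_j^{-1})\le K_0$ for $i\ne j$, and $|a_i|>4K_0+6\delta$. Each of the three quantities $(g_1^{-1}|a_j)$, $(g_2^{-1}|a_j)$, $(a_j^{-1}|z)$ exceeds $K_0+\delta$ for at most one $j$. Choose $a=a_j$ for which none does. Then $(a|az)=|a|-(a^{-1}|z)>K_0+2\delta$, which forces $(g_i^{-1}|az)\le K_0+2\delta$. Hence $|g_iaz|\ge|g_i|+|a|+|z|-4K_0-6\delta$.
\end{proof}

Call a path in the Cayley graph \emph{taut} if its length exceeds the distance between its ends by at most $2K$. Stability of quasi-geodesics and thinness of quadrilaterals \cite{GH} give a constant $D$ with two properties.
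\begin{enumerate}
\item[(G1)] Two taut paths with the same ends are within distance $D$ at equal times.
\item[(G2)] For each $R$ there is $L$ such that, if the ends of a geodesic are within $R$ of the ends of a taut path, then every vertex of the taut path at least $L$ steps from both of its ends is within $D$ of a vertex of the geodesic.
\end{enumerate}

\subsection{Measures}
For a countable group $H$, an \emph{$H$-space} is a compact metrizable space on which $H$ acts by homeomorphisms. Measures on such spaces are Borel probability measures, and are not assumed invariant unless we say so. If measures $\rho$ on $X\times Z$ and $\theta$ on $Z\times Y$ have the same $Z$-marginal, then $\rho\otimes_Z\theta$ is their coupling under which $x$ and $y$ are conditionally independent given $z$. It is a Borel function of $(\rho,\theta)$, and it is invariant if $\rho$ and $\theta$ are.

We use Doob's theorems for conditional expectations $E_n$ with respect to a decreasing sequence of sigma-algebras. For $\Phi\in L^1$ the sequence $E_n\Phi$ converges almost surely. The operator $\Phi\mapsto\sup_n|E_n\Phi|$ is of weak type $(1,1)$ with constant $1$, is bounded on $L^2$ with constant $2$, and maps $L\log L$ into $L^1$.

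\section{The Markov coding}\label{sec:coding}

\subsection{Paths and components}
A \emph{coding} is a finite directed graph with edges labelled by $G_0$, and with a vertex $o$ from which all vertices can be reached, that has the following property. If $\gamma(u)$ denotes the product of the labels along a path $u$, from left to right, then $\gamma$ maps the paths of length $n$ starting at $o$ bijectively onto $S(n)$. Codings exist by Cannon's theorem \cite{Can,GH}. It follows from the definition that $|\gamma(u)|$ is the length of $u$ for every path $u$, and that $\gamma$ is injective on the paths starting at any given vertex.

By Coornaert's theorem \cite{Coo} and submultiplicativity, there is $\lambda>1$ with
\begin{equation}\label{eq:growth}
\lambda^n\le\#S(n)\le C\lambda^n.
\end{equation}
Let $\Pi$ be the adjacency matrix of a coding and $\Paths_n(s,t)$ the set of paths of length $n$ from $s$ to $t$. The powers of the nonnegative matrix $\Pi/\lambda$ are bounded. Its eigenvalues of modulus one are therefore semisimple roots of unity, and for some $d\ge1$
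\begin{equation}\label{eq:period}
(\Pi/\lambda)^{dn}\ \text{converges exponentially fast as }n\to\infty.
\end{equation}

A strongly connected component $\Gamma$ is \emph{maximal} if its spectral radius is $\lambda$. Such components exist. No path meets two of them, since varying the time of passage would give $cn\lambda^n$ paths of length $n$. Let $(\alpha_s)$ and $(\beta_s)$ be positive left and right eigenvectors of the adjacency matrix of $\Gamma$. With a suitable normalization, the Perron--Frobenius theorem gives
\begin{equation}\label{eq:PF}
\#\Paths_n(s,t)=(\beta_s\alpha_t+o(1))\lambda^n\qquad(s,t\in\Gamma)
\end{equation}
for $n$ in one residue class modulo the period of $\Gamma$, and $\Paths_n(s,t)=\varnothing$ for other $n$.

\subsection{Covering spheres by merging paths}
For a vertex $v$ of a maximal component $\Gamma$ put
\[
Q_n(v)=\{\gamma(u)\gamma(u')^{-1}:\ u,u'\in\Paths_n(v,t),\ t\in\Gamma\}.
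\]
These sets contain the identity and increase with $n$. Let $H_v$ be the subgroup they generate.

\begin{lemma}\label{lem:cover}
There are a finite set $F\subset G$ and an integer $n_0$ such that
\[
S(n)\subset F\,Q_{\lfloor n/2\rfloor+n_0}(v)\,F\qquad\text{for all }n.
\]
Moreover, $H_v$ has finite index in $G$.
\end{lemma}

\begin{proof}
Let $B$ be the ball of radius $D$ in $G$.

\smallskip\noindent\textit{Step 1. Every $g\in G$ lies in $B\gamma(u)B$ for some path $u$ in $\Gamma$.}
For $0\le i\le n$ there are at least $c\lambda^n$ pairs $(u,u')$ of paths in $\Gamma$ that start at $v$ and have lengths $i$ and $n-i$. For each pair, two applications of Lemma~\ref{lem:ext} give an element
\[
w=\gamma(u)\,a\,g\,a'\,\gamma(u'),\qquad |a|,|a'|\le K,\quad |w|\ge n+|g|.
\]
Reading the five factors geodesically, with the first and last read along $u$ and $u'$, gives a taut path from the identity to $w$. If $w$ and $i$ are fixed, (G1) leaves boundedly many possibilities for $\gamma(u)$, hence for $(u,u')$.

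Let $i$ run over the multiples of $|g|+K+1$. We get at least $cn\lambda^n/(|g|+K+1)$ pairs $(w,i)$, whereas $w$ takes at most $C\lambda^{n+|g|}$ values. So for large $n$ some $w$ arises from two such indices $i<j$. The first taut path reads $g$ before time $j$, while the second is still reading a path in $\Gamma$. Now (G1) gives the claim.

\smallskip\noindent\textit{Step 2. Making two paths merge.}
For $z\in G$ let $R(z)$ be the set of pairs $(t,b)\in\Gamma\times B$ such that $z\in B\gamma(u)b$ for some path $u$ in $\Gamma$ ending at $t$. It is nonempty by Step~1. Take $L$ from (G2) with $R=D$. We claim that
\begin{equation}\label{eq:magic}
R(gaz)\subset R(z)\quad\text{if }|g|,|z|\ge L,\ |a|\le K,\ |gaz|\ge|g|+|z|.
\end{equation}
Indeed, let $gaz=b'\gamma(u)b$ with $b,b'\in B$. By (G2) we can split $u=u'u''$ so that $ga\in b'\gamma(u')B$, and then $z\in B\gamma(u'')b$.

Fix $z$ that minimizes $\#R(z)$ subject to $|z|\ge L$, and fix $(t,b)\in R(z)$. For this $z$ the inclusion \eqref{eq:magic} is an equality. Let $g\in S(n)$ with $n\ge2L+1$. Write $g=g_1g_2^{-1}$ with $|g_1|=\lceil n/2\rceil$ and $|g_2|=\lfloor n/2\rfloor$, and choose $a$ by Lemma~\ref{lem:ext}. Then $g_iaz\in B\gamma(u_i)b$ for paths $u_1,u_2$ in $\Gamma$ that end at $t$ and have length $n/2+O(1)$. Hence $g\in B\gamma(u_1)\gamma(u_2)^{-1}B$.

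\smallskip\noindent\textit{Step 3. Adjusting the ends.}
Append to both $u_i$ the same bounded path from $t$ to $v$, which does not change $\gamma(u_1)\gamma(u_2)^{-1}$. Prepend bounded paths so that both become loops at $v$. Every large multiple of the period of $\Gamma$ is the length of a loop at $v$, so prepending further bounded loops makes the two lengths equal. This proves the inclusion for large $n$, and for the remaining $n$ we enlarge $F$.

It follows that $G=FH_vF$ is a finite union of cosets of conjugates of $H_v$. By Neumann's lemma \cite{Neu}, if finitely many cosets cover a group then one of the subgroups has finite index.
\end{proof}

\section{Spherical sums and Markov operators}\label{sec:markov}

\subsection{Mean convergence}

\begin{prop}\label{prop:mean}
There are a normal subgroup $N$ of finite index in $G$ and a coding with the following properties.
\begin{enumerate}
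\item[(i)] The coset $\gamma(u)N$ depends only on the endpoints of the path $u$.
\item[(ii)] If $\pi$ is a unitary representation of $G$ without nonzero $N$-invariant vectors, then for all vertices $s,t$
\[
\lambda^{-n}\sum_{u\in\Paths_n(s,t)}\pi(\gamma(u))^{-1}\to0\quad\text{strongly.}
\]
\end{enumerate}
If $G$ has property \textup{(T)}, the operators in \textup{(ii)} have norm at most $Ce^{-cn}$, uniformly in $\pi$.
\end{prop}

\begin{proof}
Start with any coding. By Lemma~\ref{lem:cover} there is a normal subgroup $N$ of finite index contained in $H_v$ for every vertex $v$ of every maximal component. We first prove (ii) for this coding.

Let $\Gamma$ be a maximal component. Consider families $\varphi=(\varphi(s))_{s\in\Gamma}$ of vectors, with norm $\|\varphi\|^2=\sum_s\alpha_s\beta_s\|\varphi(s)\|^2$, and the operator
\[
(P\varphi)(t)=\sum_{s\in\Gamma}\sum_{u\in\Paths_1(s,t)}\frac{\alpha_s}{\lambda\alpha_t}\,\pi(\gamma(u))^{-1}\varphi(s).
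\]
Each $(P^l\varphi)(t)$ is a convex combination, and computing its variance gives
\[
\|\varphi\|^2-\|P^l\varphi\|^2=\lambda^{-l}\sum_{s,t\in\Gamma}\alpha_s\beta_t\sum_{u\in\Paths_l(s,t)}\bigl\|\pi(\gamma(u))^{-1}\varphi(s)-(P^l\varphi)(t)\bigr\|^2.
\]
So $P$ is a contraction, and the norms of $\varphi_n=P^n\varphi$ converge. Applying the identity to $\varphi_n$, we get for each fixed $u\in\Paths_l(s,t)$
\begin{equation}\label{eq:almost}
\|\pi(\gamma(u))^{-1}\varphi_n(s)-\varphi_{n+l}(t)\|\to0.
\end{equation}
Comparing two paths in $\Paths_l(s,t)$ shows that $\|\pi(g)\varphi_n(s)-\varphi_n(s)\|\to0$ for $g\in Q_l(s)$, hence for all $g\in N$.

By taking powers of loops, find $l\ge1$ such that each $s\in\Gamma$ has a loop $u$ of length $l$ with $\gamma(u)\in N$. Then \eqref{eq:almost} gives $\|\varphi_{n+l}-\varphi_n\|\to0$, that is, $P^n(P^l-I)\to0$ strongly. If $P^l\varphi=\varphi$, then each $\varphi(s)$ is $N$-invariant, so $\varphi=0$. By the mean ergodic theorem $P^l-I$ has dense range. Therefore $P^n\to0$ strongly, which is (ii) for $s,t\in\Gamma$.

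Now let $s,t$ be arbitrary. For some $\lambda_0<\lambda$, only $O(\lambda_0^n)$ paths of length $n$ avoid all maximal components. Every other path splits uniquely as $u_1u_2u_3$, where $u_2$ is its part inside a maximal component. There are $O(\lambda_0^{i+j})$ possibilities for $u_1,u_3$ of lengths $i,j$. So (ii) follows by dominated convergence.

To arrange (i), take as new vertices the pairs $(s,gN)$, with an edge $(s,gN)\to(t,g\gamma(e)N)$ over each edge $e$ from $s$ to $t$, and keep the part reachable from $(o,N)$. This is a coding that satisfies (i). Its operators in (ii) are matrix blocks of the old operators for $\pi\otimes\ell^2(G/N)$. That representation has no nonzero $N$-invariant vectors either, so (ii) is preserved.

Finally, let $G$, and hence $N$, have property (T). Suppose that for every $n$ there were a representation as in (ii) and a unit vector $\varphi^{(n)}$ with $\|P^n\varphi^{(n)}\|>1/2$. The ultraproduct of these representations has no nonzero $N$-invariant vectors, but contains $\varphi$ with $\|P^l\varphi\|\ge1/2$ for all $l$. This is impossible. So $\|P^n\|\le1/2$ for some $n$ and all $\pi$, and the two preceding paragraphs give the exponential bound.
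\end{proof}

From now on we fix this subgroup $N$ and this coding, and take $d$ from \eqref{eq:period}. The words \emph{invariant} and \emph{ergodic} refer to $N$ unless $G$ is named.

\subsection{The martingale}
Fix a vertex $v$ of a maximal component $\Gamma$, and take $F,n_0$ from Lemma~\ref{lem:cover}. Let $\Omega_0$ be the space of infinite paths in $\Gamma$ starting at $v$. Give the cylinder $[u]$, $u\in\Paths_n(v,t)$, the mass $\lambda^{-n}\beta_t/\beta_v$. Let $\PP$ be the product, on $\Omega=F\times\Omega_0$, of the uniform measure and this measure.

Write $\omega'\sim_n\omega$ if the two points have the same $F$-coordinate $b$ and their paths agree after the first $n$ edges. If $u',u$ are their initial segments of length $n$, put
\[
\mathbf c(\omega',\omega)=b^{-1}\gamma(u')\gamma(u)^{-1}b.
\]
This element lies in $N$ by Proposition~\ref{prop:mean}(i), does not depend on $n$, and satisfies $\mathbf c(\omega'',\omega')\mathbf c(\omega',\omega)=\mathbf c(\omega'',\omega)$. If $N$ acts on $X$, lift $\sim_n$ to $\Omega\times X$ by declaring $(\omega',\mathbf c(\omega',\omega)x)\sim_n(\omega,x)$, and let $E_n$ be the average over classes:
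\[
E_n\Phi(\omega,x)=\Av_{\omega'\sim_n\omega}\Phi(\omega',\mathbf c(\omega',\omega)x).
\]
Functions on $X$ are regarded as functions on $\Omega\times X$. If $X$ is an $N$-space, $E_n$ preserves continuity. If $\mu$ is invariant, the lifted relations preserve $\PP\otimes\mu$ and increase with $n$. The $E_n$ are then conditional expectations, and Doob's theorems apply.

For a nonnegative function $J$ on a $G$-set we have, at every point,
\begin{equation}\label{eq:dom}
\Sph_nJ(x)\le C\sum_{a\in FF}\int E_{\lfloor n/2\rfloor+n_0}(J\circ a)(\omega,x)\,d\PP(\omega).
\end{equation}
Indeed, by Lemma~\ref{lem:cover} each $g\in S(n)$ equals $a\,b^{-1}\gamma(u')\gamma(u)^{-1}b$ for some $a\in FF$, $b\in F$ and $u,u'\in\Paths_{\lfloor n/2\rfloor+n_0}(v,t)$. The corresponding term on the right has weight at least $c\lambda^{-n}$.

\subsection{Generic points}
Let $\Phi^\circ(\omega,x)$ be the mean of $\Phi(\cdot,x)$ over the copy $\{b\}\times\Omega_0$ that contains $\omega$.

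\begin{definition}
A point $x$ of an $N$-space $X$ is \emph{generic} for an invariant measure $\m$ if, for every $\Phi\in C(\Omega\times X)$,
\[
E_n\Phi(\omega,x)\to\int\Phi^\circ(\omega,x')\,d\m(x')\quad\text{for $\PP$-almost every }\omega.
\]
We then write $\m=\m_x$.
\end{definition}

It suffices to test countably many $\Phi$, so the set of generic points and the map $x\mapsto\m_x$ are Borel. A continuous equivariant map sends a point generic for $\m$ to a point generic for the image of $\m$.

\begin{lemma}\label{lem:generic}
If $\mu$ is invariant, then $\mu$-almost every $x$ is generic and $\m_x$ is its ergodic component.
\end{lemma}

\begin{proof}
We may assume that $\mu$ is ergodic. Since $E_n\Phi$ converges almost surely, it is enough to identify its $L^2$ limit for $\Phi=\mathbf 1_{\{b\}\times[u_0]}\otimes f$, where $u_0\in\Paths_l(v,s)$. Let $\omega\in\{b\}\times[u]$ with $u\in\Paths_n(v,t)$, $n\ge l$. Then
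\[
E_n\Phi(\omega,\cdot)=\frac1{\#\Paths_n(v,t)}\sum_{w\in\Paths_{n-l}(s,t)}f\circ\bigl(b^{-1}\gamma(u_0)\gamma(w)\gamma(u)^{-1}b\bigr).
\]
For $f=1$ this tends, by \eqref{eq:PF}, to $\lambda^{-l}\beta_s/\beta_v$, the mass of $[u_0]$.

If $\int f\,d\mu=0$, embed the mean zero subspace of $L^2(\mu)$ in the representation $\pi$ of $G$ induced from it, so that $f\circ g=\pi(g)^{-1}f$ for $g\in N$. As $N$ is normal, $\pi$ has no nonzero $N$-invariant vectors. With $f'=\pi(b^{-1}\gamma(u_0))^{-1}f$, the norm of $E_n\Phi(\omega,\cdot)$ is at most $C\|\lambda^{-n}\sum_w\pi(\gamma(w))^{-1}f'\|$. This tends to zero by Proposition~\ref{prop:mean}.
\end{proof}

Let $X$ be a $G$-space and let $x$ be generic. The measure $\widehat\m_x=\Av_{gN\in G/N}g_*\m_x$ is $G$-invariant, and \eqref{eq:dom} gives
\begin{equation}\label{eq:limsup}
\limsup_{n\to\infty}\Sph_nJ(x)\le C\int J\,d\widehat\m_x\qquad\text{for continuous }J\ge0.
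\end{equation}

\begin{prop}\label{prop:spheres}
If a point $x$ of a $G$-space $X$ is generic for an ergodic measure, then for every $\Phi\in C(X)$
\[
\Sph_n\Phi(x)=\sum_{gN\in G/N}\frac{\#(S(n)\cap gN)}{\#S(n)}\int\Phi\circ g\,d\m_x+o(1).
\]
\end{prop}

\begin{proof}
The point $\xi=(x,N)\in X\times G/N$ is generic for $\m_x\otimes\delta_N$. Put $\Psi(x',gN)=\Phi(x')-\int\Phi\circ g\,d\m_x$. We must show that $\Sph_n\Psi(\xi)\to0$. The ergodic components of $\widehat\m_\xi$ are the measures $g_*\m_x\otimes\delta_{gN}$, so $\Psi$ is orthogonal to the invariant functions in $L^2(\widehat\m_\xi)$. By Proposition~\ref{prop:mean}, the continuous functions
\[
J_l=\sum_t\Bigl|\lambda^{-l}\sum_{u\in\Paths_l(o,t)}\Psi\circ\gamma(u)\Bigr|
\]
satisfy $\int J_l\,d\widehat\m_\xi\to0$. Cut each path of length $n$ from $o$ after $l$ edges. The continuations from a given vertex $t$ have distinct images in $S(n-l)$, so \eqref{eq:growth} gives $|\Sph_n\Psi|\le C\,\Sph_{n-l}J_l$, with $C$ independent of $l$. Apply \eqref{eq:limsup} and let $l\to\infty$.
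\end{proof}

\section{Proof of the main theorems}\label{sec:main}

\subsection{General theorem on regular points}
Call a measure $\rho$ on an $N$-space $X$ \emph{admissible} if $\rho$-almost every point is generic for an ergodic measure. In that case define measures on $X$ and on $X^2$ by
\[
\bar\rho=\int\m_x\,d\rho(x),\qquad\rho^{[1]}=\int\delta_x\otimes\m_x\,d\rho(x).
\]
Put $\rho^{[0]}=\rho$, and $\rho^{[j+1]}=(\rho^{[j]})^{[1]}$ as long as $\rho^{[j]}$ is admissible.

\begin{definition}
A measure $\rho$ is \emph{regular} if all the $\rho^{[j]}$ are defined and admissible. A point $x$ is \emph{regular} if $\delta_x$ is.
\end{definition}

By induction $\rho^{[j]}=\int\delta_x^{[j]}\,d\rho(x)$. So the regular points form a Borel set, and $\rho$ is regular exactly when it is concentrated on this set. If $\mu$ is invariant then, by Lemma~\ref{lem:generic}, it is admissible and $\mu^{[1]}=\int\m_x\otimes\m_x\,d\mu$ is again invariant. Hence invariant measures are regular.

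\begin{thm}\label{thm:regular}
Let $\xi$ be a regular point of an $N$-space $X$, and let $\nu$ be an invariant measure on an $N$-space $Y$. Then $(\xi,y)$ is regular for $\nu$-almost every $y$.
\end{thm}

The proof is given in Section~\ref{sec:regular}.

\subsection{A maximal estimate}
When equality holds in \eqref{eq:holder}, H\"older's inequality leads to maximal functions of $L^1$ functions, which need not be integrable over $\Omega$. The following estimate, of John--Nirenberg type, supplies the missing integrability.

\begin{lemma}\label{lem:JN}
Let $\nu$ be an invariant measure on $Y$, let $0\le H\in L^1(\nu)$, and let $0<\kappa<1$. Then $\Theta(\omega)=\int(\sup_nE_nH(\omega,y))^\kappa\,d\nu(y)$ belongs to $L^q(\PP)$ for all $q<\infty$.
\end{lemma}

\begin{proof}
Assume $\int H\,d\nu=1$. Define $\Theta_{i,j}$ as $\Theta$, with the supremum restricted to $i\le n\le j$, and put $\Theta_{j+1,j}=0$. Since $\nu$ is invariant, $\Theta_{i,j}$ is constant on $\sim_i$-classes. Doob's weak type inequality, applied on the product of one $\sim_i$-class with $Y$, shows that the average of $\Theta_{0,i}$ over this class is at most $A=1/(1-\kappa)$.

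Let $\tau>0$. The set $\{\Theta_{0,j}>\tau\}$ is the disjoint union of the sets $U_i=\{\Theta_{i,j}>\tau\ge\Theta_{i+1,j}\}$. Each $U_i$ is a union of $\sim_i$-classes, and on it $\Theta_{0,j}\le\Theta_{0,i}+\tau$. Markov's inequality on each class gives
\[
\PP(\Theta_{0,j}>\tau+2A)\le\tfrac12\,\PP(\Theta_{0,j}>\tau).
\]
So $\Theta_{0,j}$ has exponential tails, uniformly in $j$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
The map $x\mapsto(f_i(gx))_{g\in G}$ is equivariant for the right shift on $[-\infty,\infty]^G$. Pushing $\mu_i$ forward, we may assume that $X_i$ is a $G$-space and that all truncations $f_i^L=\max(-L,\min(f_i,L))$ are continuous.

\smallskip\noindent\textit{Step 1. Truncated functions.}
Almost every $x_1$ is regular. By Theorem~\ref{thm:regular} and induction, universally almost every $x=(x_1,\dots,x_k)$ is regular, and Proposition~\ref{prop:spheres} applies to it. Thus $\Sph_n(\bigotimes_if_i^L)(x)$ converges along any sequence of radii tending to infinity for which all the ratios $\#(S(n)\cap gN)/\#S(n)$ converge.

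By Proposition~\ref{prop:mean}(i), the number $\#(S(n)\cap gN)$ is the sum of a fixed set of entries of $\Pi^n$. So by \eqref{eq:growth} and \eqref{eq:period} the ratios converge along each residue class modulo $d$. In the setting of \cite{BKS} they converge along even $n$, by the main theorem of that paper applied to the finite action on $G/N$.

\smallskip\noindent\textit{Step 2. Removing the truncation.}
It remains to show that, universally almost everywhere,
\begin{equation}\label{eq:trunc}
\lim_{L\to\infty}\ \sup_n\ \Sph_n\Bigl|\bigotimes_if_i-\bigotimes_if_i^L\Bigr|(x)=0.
\end{equation}
Put $\tilde f_i=\max_{a\in FF}|f_i\circ a|$. For $p_i<\infty$ let
\[
M_i^L=\sup_n\bigl(E_n(\tilde f_i^{\,p_i}\mathbf 1_{\{\tilde f_i>L\}})\bigr)^{1/p_i}.
\]
For $p_i=\infty$ let $M_i^L$ be the constant $\|f_i\mathbf 1_{\{|f_i|>L\}}\|_\infty$, and use only points on whose orbit $|f_i|\le\|f_i\|_\infty$. Write $M_i=M_i^0$. By \eqref{eq:dom}, \eqref{eq:holder} and H\"older's inequality, the supremum in \eqref{eq:trunc} is at most
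\[
C\sum_i\int M_i^L(\omega,x_i)\prod_{j\ne i}M_j(\omega,x_j)\,d\PP(\omega).
\]
By the weak type inequality and Fubini's theorem, for almost every $x_i$ we have $M_i^L(\cdot,x_i)\downarrow0$ almost surely. So \eqref{eq:trunc} follows by dominated convergence once $V_k$ is integrable, where $V_i=\prod_{j\le i}M_j(\cdot,x_j)$.

If some $p_i=1$, the other $M_j$ are constants, and Doob's $L\log L$ inequality suffices. Otherwise we choose the points successively so that $V_i\in L^{r_i}(\PP)$ with $r_i>1$, starting from $V_0=1$ and $r_0=2$. Take $1<r_i<\min(r_{i-1},p_i)$. The function $\int M_i(\cdot,x_i)^{r_i}\,d\mu_i(x_i)$ has all moments, by Lemma~\ref{lem:JN} with $\kappa=r_i/p_i$, or trivially if $p_i=\infty$. By H\"older's inequality
\[
\iint V_{i-1}^{r_i}M_i^{r_i}\,d\mu_i\,d\PP<\infty,
\]
so almost every $x_i$ will do. This choice involves no later action, and \eqref{eq:trunc} is proved.

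For convergence in $L^1(\mu_k)$, put $\Phi=\bigotimes_{i<k}f_i$ and $\Phi^L=\bigotimes_{i<k}f_i^L$. The truncated averages converge boundedly. The truncation error has $L^1(\mu_k)$-norm at most
\[
\|f_k\|_1\,\Sph_n|\Phi-\Phi^L|+\|f_k-f_k^L\|_1\,\Sph_n|\Phi|,
\]
evaluated at $(x_1,\dots,x_{k-1})$. This tends to zero uniformly in $n$, by \eqref{eq:trunc} for $k-1$ terms. \qed

\begin{remark}\label{rem:limit}
Proposition~\ref{prop:spheres} expresses the limit through the measure $\m_{x_1,\dots,x_k}$ and the limit distribution of the spheres in $G/N$. For $k=1$ it gives $\Sph_nf-\Sph_n\EE(f|\mathcal I_N)\to0$ almost surely along all radii, where $\mathcal I_N$ is the sigma-algebra of $N$-invariant sets.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:T}}
Let $G$ have property (T). Put $\TT_n=\lambda^{-n}\#S(n)\,\Sph_n$, and for a vertex $t$ let
\[
\Delta_{l,t}\Phi=\lambda^{-l-d}\sum_{u\in\Paths_{l+d}(o,t)}\Phi\circ\gamma(u)-\lambda^{-l}\sum_{u\in\Paths_l(o,t)}\Phi\circ\gamma(u).
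\]
In every measure-preserving action of $G$ we have
\begin{equation}\label{eq:Delta}
\|\Delta_{l,t}\|_{L^2\to L^2}\le Ce^{-cl}.
\end{equation}
On invariant functions this follows from \eqref{eq:period} and Proposition~\ref{prop:mean}(i). On their orthogonal complement it is the last assertion of that proposition.

\begin{lemma}\label{lem:exp}
For each $k\ge0$ there is $\eps_k>0$ with the following property. Let $\mathcal A_n$ be index sets of size $O(e^{\eps_kn})$, and let each action $X_i$ come with functions $f_{i,n,a}$, $a\in\mathcal A_n$, bounded by $1$. Then universally almost everywhere
\[
\max_{a\in\mathcal A_n}\Bigl|(\TT_{n+d}-\TT_n)\bigotimes_{i\le k}f_{i,n,a}\Bigr|=O(e^{-\eps_kn}).
\]
\end{lemma}

\begin{proof}
For $k=0$ the product is $1$ and we use \eqref{eq:period}. Let $k\ge1$. As before we may assume that all the functions are continuous and that $\xi=(x_1,\dots,x_{k-1})$ is regular. Put $\Phi=\bigotimes_{i<k}f_{i,n,a}$, $h=f_{k,n,a}$, and $l=\lfloor\eta n\rfloor$ with a small $\eta<1/2$. Cutting paths $n-l$ edges before their ends and using the Cauchy--Schwarz inequality, we get
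\[
\|(\TT_{n+d}-\TT_n)(\Phi\otimes h)(\xi,\cdot)\|_2^2\le C\,\TT_{n-l}J(\xi),
\]
where $J(\xi')=\sum_t\|\Delta_{l,t}(\Phi\otimes h)(\xi',\cdot)\|_2^2$.

The function $J$ is a linear combination of the functions $(\Phi\circ g)(\Phi\circ g')$, $|g|,|g'|\le l+d$, and the absolute values of the coefficients have bounded sum. These functions are tensor products that do not involve $X_k$. Apply the inductive hypothesis to them, taking as the index set at stage $n'$ all the quadruples $(n,a,g,g')$ with $n\le2n'$. This set has size $O(e^{\eps_{k-1}n'})$ if $\eta$ and $\eps_k$ are small. Summing over $n'=n-l+jd$, $j\ge0$, we obtain
\[
\TT_{n-l}J(\xi)\le\limsup_{n'\to\infty}\TT_{n'}J(\xi)+O(e^{-\eps_{k-1}n/2}),
\]
uniformly in $a$. By \eqref{eq:limsup}, and by \eqref{eq:Delta} for the measure $\widehat\m_\xi\otimes\mu_k$, the upper limit is at most $Ce^{-cl}$. For small $\eps_k$, Chebyshev's inequality and the Borel--Cantelli lemma finish the proof.
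\end{proof}

For any nonnegative $\phi_{i,n}\in L^1(\mu_i)$, we have universally almost everywhere
\begin{equation}\label{eq:crude}
(\TT_n+\TT_{n+d})\bigotimes_i\phi_{i,n}=O\Bigl(n^{2k}\prod_i\|\phi_{i,n}\|_1\Bigr).
\end{equation}
This follows by induction on $k$: integrate in $x_k$, then use Markov's inequality and the Borel--Cantelli lemma.

Now let $f_i\in L^{p_i}$ with $p_i>1$, and at stage $n$ truncate at height $L_n=e^{\eps_kn/(2k)}$. By Lemma~\ref{lem:exp}, $(\TT_{n+d}-\TT_n)\bigotimes_if_i^{L_n}=O(e^{-\eps_kn/2})$. The norms $\|f_i-f_i^{L_n}\|_1$ decay exponentially, so by \eqref{eq:crude} the truncation error does too. Hence $\TT_{dn+r}\bigotimes_if_i$ converges exponentially fast. So does $\TT_{dn+r}1\ge1$, and dividing proves Theorem~\ref{thm:T}. \qed

\section{Proof of Theorem~\ref{thm:regular}}\label{sec:regular}

All spaces in this section are $N$-spaces and all functions are real.

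\subsection{An orthogonality criterion}
Let $\rho$ be an admissible measure on $X\times Z$ whose $Z$-marginal $\zeta$ is invariant. Then $\bar\rho$ also has $Z$-marginal $\zeta$. We write the points of $\rho\otimes_Z\bar\rho$ as $(x,\tilde x,z)$, where $(x,z)$ has law $\rho$. Let $\theta$ be an invariant measure on $Z\times Y$ with $Z$-marginal $\zeta$.

Let $\mathcal W\subset C(X\times Z)$ be finite and let $(x,z)\mapsto W_{x,z}\in\mathcal W$ be Borel. Below, the subscript of $W_{x,z}$ is held fixed when $E_n$ is applied. Put $(W'\otimes W)(x,\tilde x,z)=W'(x,z)W(\tilde x,z)$ and
\[
R_n(\omega,x,\tilde x,z)=\max_{W\in\mathcal W}|E_n(W_{x,z}\otimes W)(\omega,x,\tilde x,z)|.
\]

\begin{lemma}\label{lem:orth}
For $h\in C(\Omega\times Z\times Y)$ with $|h|\le1$, the number
\[
\Lambda=\int\limsup_n|E_n(W_{x,z}h)(\omega,x,z,y)|\,d\PP\,d(\rho\otimes_Z\theta)
\]
satisfies $\Lambda^2\le\int\limsup_nR_n\,d\PP\,d(\rho\otimes_Z\bar\rho)$.
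\end{lemma}

The point is that the upper bound does not involve $Y$.

\begin{proof}
\textit{Step 1. Dual functions.}
Let $\Sigma=\Omega\times Z\times Y$, with the measure $ds=d(\PP\otimes\theta)$. The lifted relations $\sim_n$ preserve this measure. Let $\rho_z$ be the conditional law of $x$ given $z$ under $\rho$. For $s=(\omega,z,y)$ we write $\rho_s=\rho_z$, and $\mathbf c(t,s)$ denotes the cocycle of the $\Omega$-coordinates of $t$ and $s$. Put
\[
\mathcal K(s,x;t)=W_{x,z}(\mathbf c(t,s)x,\mathbf c(t,s)z),\qquad A_n\phi(s,x)=\Av_{t\sim_ns}\mathcal K(s,x;t)\phi(t).
\]
Then $\Lambda=\iint\limsup_n|A_nh|\,d\rho_s\,ds$. By monotone convergence there are finite intervals of integers $I_1<I_2<\cdots$ with
\[
\iint\max_{n\in I_j}|A_nh|\,d\rho_s\,ds\ge\Lambda-1/j.
\]
Choose measurable $\psi_n(s,x)$ with $\sum_{n\in I_j}|\psi_n|\le1$ and $\sum_{n\in I_j}\psi_nA_nh=\max_{n\in I_j}|A_nh|$. Define functions on $\Sigma$ by
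\[
U_j(t)=\sum_{n\in I_j}\Av_{s\sim_nt}\int\psi_n(s,x)\mathcal K(s,x;t)\,d\rho_s(x).
\]
For $\phi\in L^2(\Sigma)$ we have $\langle U_j,\phi\rangle=\iint\sum_{n\in I_j}\psi_nA_n\phi\,d\rho_s\,ds$. In particular $\langle U_j,h\rangle\ge\Lambda-1/j$. Since $|A_n\phi|\le\max_{\mathcal W}\|W\|_\infty\,E_n|\phi|$, Doob's inequality shows that $(U_j)$ is bounded in $L^2(\Sigma)$.

\smallskip\noindent\textit{Step 2. Their inner products.}
Let $j<j'$, $n\in I_j$ and $n'\in I_{j'}$. The corresponding term of $\langle U_j,U_{j'}\rangle$ is an integral over triples $(t,s',s)$ with $s'\sim_nt$ and $s\sim_{n'}t$. As $n<n'$, the same law on triples is obtained by choosing first $s$, then $s'\sim_{n'}s$ uniformly, and then $t\sim_ns'$ uniformly. So the term equals
\[
\iint\psi_{n'}(s,x)\Av_{s'\sim_{n'}s}\int\psi_n(s',x')\Bigl[\Av_{t\sim_ns'}\mathcal K(s',x';t)\mathcal K(s,x;t)\Bigr]d\rho_{s'}(x')\,d\rho_s(x)\,ds.
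\]
Write $s'=(\omega',z',y')$. By the cocycle identity the bracket equals
\[
E_n(W_{x',z'}\otimes W_{x,z})(\omega',x',\mathbf c(s',s)x,z'),
\]
so its modulus is at most $R_n(\omega',x',\mathbf c(s',s)x,z')$. Summing over $n$ and $n'$ gives
\begin{equation}\label{eq:inner}
|\langle U_j,U_{j'}\rangle|\le\int\max_{n'\in I_{j'}}E_{n'}\Psi_j\,d\PP\,d\rho,
\end{equation}
where
\[
\Psi_j(\omega,\tilde x,z)=\int\max_{n\in I_j}R_n(\omega,x,\tilde x,z)\,d\rho_z(x).
\]

\smallskip\noindent\textit{Step 3. Passing to the limit.}
We claim that the right side of \eqref{eq:inner} tends to $\int\Psi_j\,d\PP\,d\bar\rho$ as $j'\to\infty$. For a continuous function in place of $\Psi_j$ this holds because $\rho$-almost every point is generic. Now $z\mapsto\Psi_j(\cdot,\cdot,z)$ is a bounded Borel map into the separable space $C(\Omega\times X)$. So for each $\eps>0$ there is a continuous $\Psi$ with $|\Psi_j-\Psi|\le e(z)$, where $\|e\|_{L^2(\zeta)}<\eps$. Since $\zeta$ is invariant, $\int\sup_nE_ne\,d\PP\,d\zeta\le2\eps$. This proves the claim.

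Pass to a subsequence along which $U_j\to U$ weakly. Then $\Lambda\le\langle U,h\rangle\le\|U\|$, and
\[
\|U\|^2=\lim_j\lim_{j'}\langle U_j,U_{j'}\rangle\le\limsup_j\int\max_{n\in I_j}R_n\,d\PP\,d(\rho\otimes_Z\bar\rho).
\]
The $R_n$ are uniformly bounded, so Fatou's lemma completes the proof.
\end{proof}

\subsection{Relative products over infinitely many copies}
Now let $Z=X^{\NN}$. Writing $z=(z_1,z^+)$ identifies $Z$ with $X\times Z$. For a measure $\sigma$ on $X\times Z$, let $\sigma^+$ be its image under $(x,z)\mapsto(x,z^+)$.

\begin{prop}\label{prop:relative}
Let $\rho$ be an admissible measure on $X\times Z$ with $\rho^+=\rho$, whose $Z$-marginal $\zeta$ equals $\bar\rho$ under this identification. Let $\theta$ be an invariant measure on $Z\times Y$ with $Z$-marginal $\zeta$. Then $\rho\otimes_Z\theta$ is admissible, and
\[
\m_{x,z,y}=\m_{x,z}\otimes_Z\m_{z,y}\qquad\text{for $\rho\otimes_Z\theta$-almost every }(x,z,y).
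\]
\end{prop}

\begin{proof}
\textit{Step 1. Conditional independence.}
We use a standard device from the proof of de Finetti's theorem, cf.\ \cite{Kal}. For $f\in C(X)$ and a measure $\sigma$ on $X\times Z$, let $f_\sigma(z)=\EE_\sigma(f(x)\,|\,z)$. Then $f_{\sigma^+}(z^+)$ is an orthogonal projection of $f_\sigma(z)$. Hence $\|f_{\sigma^+}\|_{L^2(\sigma^+)}\le\|f_\sigma\|_{L^2(\sigma)}$, with equality only if $f_\sigma(z)=f_{\sigma^+}(z^+)$ almost everywhere.

For $\sigma=\rho$ equality holds for all $f$. So under $\rho$ the coordinates $x$ and $z_1$ are conditionally independent given $z^+$. The pairs $(x,z^+)$ and $(z_1,z^+)$ have laws $\rho$ and $\bar\rho$. Therefore
\begin{equation}\label{eq:self}
\text{under $\rho$, the triple $(x,z_1,z^+)$ has law $\rho\otimes_Z\bar\rho$.}
\end{equation}
For $\sigma=\m_{x,z}$ we have $\sigma^+=\m_{x,z^+}$. Since $\rho^+=\rho$, the two norms have the same $\rho$-integral, so they are equal almost everywhere. By \eqref{eq:self} we can restate this as follows. For $\rho\otimes_Z\bar\rho$-almost every $(x,\tilde x,z)$, the point $(x,\tilde x,z)$ is generic, and if $(x',\tilde x',z')$ has law $\m_{x,\tilde x,z}$ then
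\begin{equation}\label{eq:cond}
\EE(f(x')\,|\,\tilde x',z')=f_{\m_{x,z}}(z').
\end{equation}

\smallskip\noindent\textit{Step 2. Genericity.}
Let $f\in C(X)$ and $h\in C(\Omega\times Z\times Y)$ be bounded by $1$, and let $\eps>0$. Take a dense sequence $(q_i)$ in the unit ball of $C(Z)$. The numbers
\[
\|f_{\m_{x,z}}-q_i\|_{L^1(\m_z)}=\sup_{i'}\int(f-q_i)q_{i'}\,d\m_{x,z}
\]
are Borel in $(x,z)$, and their infimum over $i$ is zero. Choosing the best $q_i$ from a long initial segment, we obtain a Borel map $(x,z)\mapsto q_{x,z}$ with finitely many values such that
\[
e(x,z):=\|f_{\m_{x,z}}-q_{x,z}\|_{L^1(\m_z)}\quad\text{satisfies}\quad\int e\,d\rho<\eps.
\]

Apply Lemma~\ref{lem:orth} with $W_{x,z}=f-q_{x,z}$. These functions are bounded by $2$. By genericity and \eqref{eq:cond}, almost everywhere
\[
\lim_nR_n=\max_{W\in\mathcal W}\Bigl|\int(f_{\m_{x,z}}-q_{x,z})(z')\,W(\tilde x',z')\,d\m_{x,\tilde x,z}\Bigr|\le2e(x,z).
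\]
Hence $\Lambda\le\sqrt{2\eps}$. Also $\theta$-almost every $(z,y)$ is generic, so $E_n(q_{x,z}h)$ tends to $\int q_{x,z}h^\circ\,d\m_{z,y}$. This limit is within $e(x,z)$ of
\[
\int f_{\m_{x,z}}h^\circ\,d\m_{z,y}=\int fh^\circ\,d(\m_{x,z}\otimes_Z\m_{z,y}).
\]
Altogether,
\[
\int\limsup_n\Bigl|E_n(fh)-\int fh^\circ\,d(\m_{x,z}\otimes_Z\m_{z,y})\Bigr|\,d\PP\,d(\rho\otimes_Z\theta)\le\sqrt{2\eps}+\eps.
\]
Let $\eps\to0$. Countably many products $fh$ span a dense subspace of $C(\Omega\times X\times Z\times Y)$. So almost every $(x,z,y)$ is generic for the invariant measure $\m_{x,z}\otimes_Z\m_{z,y}$.

\smallskip\noindent\textit{Step 3. Ergodicity.}
The invariant measure $\bar\rho$ also satisfies the hypotheses of the proposition, with the same $\zeta$. Apply Step~2 to it. As $\bar\rho\otimes_Z\theta$ is invariant, Lemma~\ref{lem:generic} shows that $\m_{x,z}\otimes_Z\m_{z,y}$ is ergodic for $\bar\rho\otimes_Z\theta$-almost every point. It therefore suffices to check that the pair $(\m_{x,z},\m_{z,y})$ has the same law under $\rho\otimes_Z\theta$ and under $\bar\rho\otimes_Z\theta$.

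Let $a,b$ be bounded Borel functions on the two spaces of measures. The function $\EE_\theta(b(\m_{z,y})\,|\,z)$ is invariant, so it equals $b'(\m_z)$ for some Borel $b'$ and $\zeta$-almost every $z$. Thus
\[
\int a(\m_{x,z})\,b(\m_{z,y})\,d(\rho\otimes_Z\theta)=\int a(\m_{x,z})\,b'(\m_z)\,d\rho,
\]
and likewise for $\bar\rho$. Since $\m_z$ is a marginal of $\m_{x,z}$, the right side depends only on the law of $\m_{x,z}$. This law is the same under $\rho$ and $\bar\rho$, because $\m_{x,z}$ is ergodic for $\rho$-almost every $(x,z)$, and is therefore concentrated on points generic for itself.
\end{proof}

\subsection{Conclusion of the proof}
We need three observations on regular measures.

First, continuous equivariant maps preserve regularity and commute with the operations $\rho\mapsto\rho^{[j]}$, since factors of ergodic measures are ergodic.

Second, a measure on a countable product is regular if its projections to all finite subproducts are. Indeed, both genericity and ergodicity can be tested on finite subproducts.

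Third, if $\nu$ is invariant and $\delta_x\otimes\nu$ is admissible, then
\begin{equation}\label{eq:bar}
\overline{\delta_x\otimes\nu}=\m_x\otimes\nu.
\end{equation}
To see this, let $n\to\infty$ in the identity $\int E_n(f\otimes h)(\omega,x,y)\,d\nu(y)=E_nf(\omega,x)\int h\,d\nu$. For regular $\rho$ it follows that $\overline{\rho^{[1]}}=\int\m_x\otimes\m_x\,d\rho$. This equals $(\bar\rho)^{[1]}$, because the $\m_x$ are ergodic. By induction,
\begin{equation}\label{eq:commute}
\overline{\rho^{[j]}}=(\bar\rho)^{[j]}\qquad\text{for all }j.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
Put $\mu=\m_\xi$ and $\rho=\delta_\xi\otimes\mu^{\NN}$. For each $l$, the measure $\delta_\xi\otimes\mu^l$ is a coordinate projection of $\delta_\xi^{[l]}$. Indeed, at every doubling the first new coordinate has conditional law $\m_\xi$, whatever the old coordinates are. By the first two observations, $\rho$ is regular. By \eqref{eq:bar}, $\bar\rho=\mu\otimes\mu^{\NN}$.

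Let $\mathbf X_j=X^{2^j}$, $\mathbf Y_j=Y^{2^j}$ and $\mathbf Z_j=\mathbf X_j^{\NN}$. After regrouping coordinates, $\rho^{[j]}$ is a measure on $\mathbf X_j\times\mathbf Z_j$, and $\theta_j=(\mu^{\NN}\otimes\nu)^{[j]}$ is an invariant measure on $\mathbf Z_j\times\mathbf Y_j$. Both have $\mathbf Z_j$-marginal $(\mu^{\NN})^{[j]}$. By \eqref{eq:commute}, this marginal is identified with $\overline{\rho^{[j]}}=(\mu\otimes\mu^{\NN})^{[j]}$. Moreover $(\rho^{[j]})^+=\rho^{[j]}$, since $\rho^+=\rho$. So Proposition~\ref{prop:relative} applies for every $j$, and
\[
\tau_j=\rho^{[j]}\otimes_{\mathbf Z_j}\theta_j
\]
is admissible.

The formula in that proposition shows how to sample $\tau_j^{[1]}$. Choose $z$, and then $z'$ with law $\m_z$. Choose $x$ from $\rho^{[j]}$ given $z$, and then $x'$ from $\m_{x,z}$ given $z'$. Independently, choose $y$ from $\theta_j$ given $z$, and then $y'$ from $\m_{z,y}$ given $z'$. Thus $(x,x')$ and $(y,y')$ are conditionally independent given $(z,z')$, and the two marginals are $\rho^{[j+1]}$ and $\theta_{j+1}$. In other words, $\tau_j^{[1]}=\tau_{j+1}$.

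Hence $\tau_0=\delta_\xi\otimes\mu^{\NN}\otimes\nu$ is regular, and so is its projection $\delta_\xi\otimes\nu$.
\end{proof}

\end{document}
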